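\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\baselineskip=17pt

\title{On sums of two rationals and a question of Bourgain}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $\alpha$ be irrational. We prove that for infinitely many $N$ there are integers $a_1, a_2$ and $1 \le q_1, q_2 \le N$ with
  \[
    \Big| \alpha - \frac{a_1}{q_1} - \frac{a_2}{q_2} \Big| \le N^{-3-c/\log\log N}, \qquad
    \|q_1q_2\alpha\| \le N^{-1-c/\log\log N},
  \]
  where $c > 0$ is absolute. The best earlier bounds for general $\alpha$ were $N^{-3+\epsilon}$ and an ineffective $o(N^{-1})$. The proof is elementary.
\end{abstract}

\maketitle

\section{Introduction}

This note concerns the accuracy with which a real number $\alpha$ can be approximated by a sum of two rationals with bounded denominators. We consider the quantities
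\[
  \delta(\alpha,N) = \min \Big| \alpha - \frac{a_1}{q_1} - \frac{a_2}{q_2} \Big|, \qquad
  \Delta(\alpha,N) = \min \|q_1q_2\alpha\|,
\]
where the minima are over integers $a_1, a_2$ and $1 \le q_1, q_2 \le N$, and $\|\cdot\|$ is the distance to the nearest integer. The two are linked by the fact that $b/(q_1q_2)$ has the form $a_1/q_1 + a_2/q_2$ whenever $q_1$ and $q_2$ are coprime.

Approximation by sums of rationals is the problem that led Chan and Kumchev \cite{ChKu05, ChKu12} to the moments of $\sum_{q \le N} c_q(n)$, where $c_q(n)$ is the Ramanujan sum. The square of this sum is the $n$th Fourier coefficient of the counting measure on sums of two Farey fractions. If the nonzero frequencies are estimated in absolute value, their formula for the second moment gives $\delta(\alpha,N) \ll N^{-2}$. To do better, one has to take account of the rational approximations to $\alpha$. By Dirichlet's theorem, for any $X \ge 1$ there are integers $a, q$ with
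\begin{equation}\label{eq1.1}
  \Big| \alpha - \frac aq \Big| \le \frac 1{qX}, \qquad 1 \le q \le X, \qquad \gcd(a,q) = 1.
\end{equation}
Chan \cite{Chan08} proved that \eqref{eq1.1} implies $\delta(\alpha,N) \ll N^{\epsilon}/(qX)$ when $X = N^{3/2}$, and he conjectured the same for $X = N^2$. Our first result passes the exponent $3/2$.

\begin{theorem}\label{th1}
  Let $N$ be large and $X = N^{3/2 + c/\log\log N}$, where $c = 10^{-9}$. If $\alpha$ is any real number and \eqref{eq1.1} holds, then
  \[
    \delta(\alpha,N) \le \frac 1{qX}.
  \]
\end{theorem}

The exponent $3/2$ is a natural barrier. When $q$ and $X$ are about $N^{3/2}$, the error $1/(qX)$ is about $N^{-3}$. For denominators of size $N$ this corresponds to $\Delta(\alpha,N) \ll N^{-1}$, which is what Dirichlet's theorem gives with $q_1 = 1$. Bourgain asked whether the second factor allows an improvement for arbitrary $\alpha$ (see \cite[\S1.4]{EiLi23}). Einsiedler and Lindenstrauss \cite{EiLi23} showed that $\liminf_{N \to \infty} N\Delta(\alpha,N) = 0$ for every $\alpha$. Their proof rests on a classification of invariant measures on an adelic quotient and gives no rate. Hille \cite{Hill26} has recently proved that $\alpha n^2$ has Poissonian pair correlation when the irrationality exponent of $\alpha$ is less than $3$, and this implies $N\Delta(\alpha,N) \to 0$ for such $\alpha$. The essentially optimal bound $\Delta(\alpha,N) \ll N^{-2+\epsilon}$ is known for almost all $\alpha$ and for some special numbers, such as square roots of rationals \cite{BBRR17}.

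Our main theorem answers Bourgain's question with an explicit saving. It also allows one factor to be much smaller than the other.

\begin{theorem}\label{th2}
  Let $0 < \epsilon \le 1/2$ be fixed, let $M$ be large in terms of $\epsilon$, and let
  \[
    Y = M^{10^{-8}\epsilon/\log\log M}, \qquad M \le K \le \exp(Y).
  \]
  Suppose that
  \begin{equation}\label{eq1.2}
    \Big| \alpha - \frac aq \Big| \le \frac 1{q^2}, \qquad \gcd(a,q) = 1, \qquad KM^{\epsilon} \le q \le KM^{1-\epsilon}.
  \end{equation}
  Then there are coprime positive integers $q_1 \le M$, $q_2 \le K$ and an integer $b$ such that
  \[
    \Big| \alpha - \frac b{q_1q_2} \Big| \le \frac 1{MK^2Y}.
  \]
  In particular, $\|q_1q_2\alpha\| \le (KY)^{-1}$.
\end{theorem}

\begin{corollary}\label{cor}
  Let $\alpha$ be irrational, and consider the inequalities
  \begin{equation}\label{eq1.3}
    \delta(\alpha,N) \le N^{-3-c/\log\log N}, \qquad \Delta(\alpha,N) \le N^{-1-c/\log\log N}.
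  \end{equation}
  \begin{enumerate}[\upshape (i)]
    \item They hold with $c = 10^{-9}$ for infinitely many integers $N$.
    \item If the irrationality exponent of $\alpha$ is less than $3$, they hold with some $c = c(\alpha) > 0$ for all large $N$.
  \end{enumerate}
\end{corollary}

Since $4q_1q_2 = (q_1+q_2)^2 - (q_1-q_2)^2$, the corollary also shows that two of the points $\alpha n^2$ with $0 \le n \le 2N$ lie within $4N^{-1-c/\log\log N}$ of each other modulo one. This is below the mean spacing by more than any power of $\log N$.

A hypothesis such as \eqref{eq1.2} is necessary, as is observed in \cite{Chan08, EiLi23}. If $q$ is a prime in $(K,2K]$ not dividing $a$, and $|\alpha - a/q| \le (4MK^2)^{-1}$, then $\|q_1q_2\alpha\| \ge (4K)^{-1}$ for all $q_1 \le M$ and $q_2 \le K$. The case $M = K$ of this example accounts for the number $3$ in part (ii).

We prove Theorem \ref{th2} with $q_1 = rpd$, where $r$ and $p$ are large primes and $d$ divides a fixed integer $W$. Each admissible $d$ offers a small chance of success, and the outcome is governed by the residues modulo $W^2$ of the denominators of the two Farey fractions adjacent to $rp\alpha$. We show that very few residues fail for every $d$, and that the denominators cannot concentrate on those residues. For the second step we first fix the corresponding residues for $r\alpha$, and then bound coincidences modulo $p$ by counting prime divisors of determinants. This form of Gallagher's larger sieve \cite{Gall71} is due to Hille \cite[Proposition 5.2]{Hill26}. He combines it with spectral bounds for Hecke operators and an average over about $(\log N)^{1/4}$ small primes, and his equidistribution estimate saves $(\log N)^{1/16}$. The main new ingredient here is a set of divisors $d$ whose size is exponential in the number of prime factors of $W$ and whose outcomes are almost pairwise independent. We also replace the spectral theory by a count of integer matrices.

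We do not obtain a fixed power saving, and we have not tried to optimize the constants. An integer $W \le M$ has at most $M^{O(1/\log\log M)}$ divisors, so the shape of $Y$ is the limit of the argument. It would be very interesting to know whether every irrational $\alpha$ satisfies $\Delta(\alpha,N) \le N^{-1-\eta}$ infinitely often, for some $\eta > 0$.

\section{Small $q$: A counting argument}
\label{s2}

In this section, we prove Theorem \ref{th1} for $q < N^{5/4}$ and reduce the remaining assertions to Theorem \ref{th2}.

Suppose that $|\alpha - a/q| \le q^{-2}$ and $\gcd(a,q) = 1$. Then
\begin{equation}\label{eq2.1}
  \|h\alpha\| \ge \frac 1q - \frac h{q^2} \ge \frac 1{2q} \qquad (1 \le h \le q/2).
\end{equation}
The points $n\alpha$ are therefore $(2q)^{-1}$-separated modulo one as $n$ runs over an interval of length $q/2$. Hence, for $x, \eta > 0$,
\begin{equation}\label{eq2.2}
  \#\{ 1 \le n \le x : \|n\alpha\| \le \eta \} \ll (x/q + 1)(q\eta + 1).
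\end{equation}

Given reals $\beta$ and $Q \ge 1$, let $l/k \le \beta < l'/k'$ be consecutive among the reduced fractions with denominators at most $Q$. We call $(k,k')$ the \emph{Farey pair of $\beta$ of order $Q$}. By the basic properties of Farey fractions,
\begin{equation}\label{eq2.3}
  kl' - k'l = 1, \qquad k + k' > Q, \qquad |k\beta - l| \le \frac 1{k'}, \qquad |k'\beta - l'| \le \frac 1k.
\end{equation}
In particular, $\max(k,k') > Q/2$, and so
\begin{equation}\label{eq2.4}
  \|\min(k,k')\beta\| \le 2/Q.
\end{equation}

Now let $N, X, q$ be as in Theorem \ref{th1}. If $q \le N$, we use the sum $a/q + 0/1$. Suppose that $N < q < N^{5/4}$, and put $V = 8qX/N^2$. For a prime $m$ in $(N/2,N]$, let $(k,k')$ be the Farey pair of $m\alpha$ of order $N/2$. If $\min(k,k') < V$, then by \eqref{eq2.4} the integer $n = m\min(k,k')$ satisfies $n \le NV$ and $\|n\alpha\| \le 4/N$. By \eqref{eq2.2}, the number of such $n$ is
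\[
  \ll (X/N + 1)(q/N + 1) \ll N^{4/5},
\]
and each of them has at most two prime factors exceeding $N/2$. Consequently, some prime $m$ has $\min(k,k') \ge V$. For this $m$,
\[
  \Big| \alpha - \frac l{mk} \Big| \le \frac 1{mkk'} \le \frac 8{N^2V} = \frac 1{qX}.
\]
Since $k < m$, the numbers $m$ and $k$ are coprime, and we obtain $\delta(\alpha,N) \le 1/(qX)$.

When $N^{5/4} \le q \le X$, we apply Theorem \ref{th2} with $M = K = N$ and $\epsilon = 1/4$. It gives $\delta(\alpha,N) \le N^{-3}Y^{-1} \le X^{-2} \le 1/(qX)$, which proves Theorem \ref{th1}. Part (i) of Corollary \ref{cor} follows from the same case of Theorem \ref{th2}, on letting $a/q$ run through the convergents of $\alpha$ and taking $N = \lceil q^{2/3} \rceil$.

In part (ii), there is an $\epsilon \in (0,1/3]$ such that consecutive large convergent denominators $q^- < q$ of $\alpha$ satisfy $q \le (q^-)^{2-3\epsilon}$. The least convergent denominator $q \ge N^{1+\epsilon}$ is then at most $N^{(1+\epsilon)(2-3\epsilon)} \le N^{2-\epsilon}$, and Theorem \ref{th2} applies with $M = K = N$.

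\section{Large $q$: A sieve argument}
\label{s3}

We now turn to Theorem \ref{th2}. A pair $(s,s')$ of residues modulo $h$ is called \emph{primitive} if $\gcd(s,s',h) = 1$. We need the following lemma, which is proved in \S\ref{s4}.

\begin{lemma}\label{l1}
  For every large integer $t$ there are a squarefree integer $W$, a real number $D$ with
  \[
    t^{20t} \le D \le W \le t^{7000t},
  \]
  and a set $\mathcal D \subset (D,2D]$ of divisors of $W$ with the following property. Let $8 \le H \le 2^t$ and $Z = (D/H)^{1/2}$, and for $i = 1,2,3$ put
  \[
    \mathcal B_i = \{ (u,u') \in \mathbb Z^2 : iZ < u \le (i+1)Z, \ Z < u' \le 2Z, \ \gcd(u,u') = 1 \}.
  \]
  Call a primitive pair $(s,s')$ modulo $W^2$ \emph{good} if for each $i$ there are $d \in \mathcal D$ and $(u,u') \in \mathcal B_i$ with
  \[
    \gcd(su + s'u', d^2) = d,
  \]
  and \emph{bad} otherwise. Then the proportion $\rho$ of bad pairs among the primitive pairs satisfies $\rho \ll Ht2^{-t}$.
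\end{lemma}

Multiplication by a unit modulo $W^2$ preserves the set of bad pairs. We also note that two distinct points $(u,u')$, $(v,v')$ of $\mathcal B_1 \cup \mathcal B_2 \cup \mathcal B_3$ satisfy
\[
  0 < |uv' - u'v| < 8Z^2 \le D.
\]
If $(s,s')$ is primitive modulo $h$, and $h$ divides both $su + s'u'$ and $sv + s'v'$, then $h$ divides $uv' - u'v$. Thus, for such a pair,
\begin{equation}\label{eq3.1}
  \#\{ (u,u') \in \mathcal B_1 \cup \mathcal B_2 \cup \mathcal B_3 : h \mid su + s'u' \} \le 1 \qquad (h > D).
\end{equation}

In the rest of this section, implied constants may depend on $\epsilon$. We use freely that $Y$ exceeds any fixed power of $\log M$ and is smaller than any fixed positive power of $M$. We apply Lemma \ref{l1} with
\[
  t = \Big\lfloor \frac{\epsilon\log M}{10^6\log\log M} \Big\rfloor, \qquad H = Y^7.
\]
Since $\log t \le \log\log M$ and $2^t \ge Y^{69}$, we have
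\begin{equation}\label{eq3.2}
  D \le W \le M^{\epsilon/100}, \qquad \rho \ll Y^{-60}.
\end{equation}
Further, we set
\[
  U = Y^5, \quad P = M^{\epsilon/10}, \quad R = \frac M{8PD}, \quad Q_1 = \frac{KD}{8Z}, \quad Q_0 = Q_1P^{1/2}.
\]
Then $Q_1 = K(DH)^{1/2}/8$, and \eqref{eq1.2} and \eqref{eq3.2} give
\begin{equation}\label{eq3.3}
  R \ge M^{1-\epsilon/8}, \qquad W^4 \le P, \qquad PW^4 \le R, \qquad K \le Q_1 \le Q_0 \le q \le K^2M^{-\epsilon}.
\end{equation}

From now on, $r$ and $p$ denote primes in $(R,2R]$ and $(P,2P]$, respectively. The number of pairs $(r,p)$ is $\gg RP(\log M)^{-2}$. We write $(k,k')$ for the Farey pair of $r\alpha$ of order $Q_0$, and $(k_1,k_1')$ for the Farey pair of $rp\alpha$ of order $Q_1$. The corresponding numerators are $l,l'$ and $l_1,l_1'$. We say that a Farey pair of order $Q$ is \emph{balanced} if both its entries are at least $Q/U$. Our aim is to find $r$ and $p$ for which $(k_1,k_1')$ is balanced and good.

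We begin with balance. Let $Q \in \{Q_0,Q_1\}$ and $R \le T \le M$. If $m \le T$ and the Farey pair of $m\alpha$ of order $Q$ is not balanced, then by \eqref{eq2.4} $m$ divides a positive integer $n \le TQ/U$ with $\|n\alpha\| \le 2/Q$. By \eqref{eq2.2} and \eqref{eq3.3}, the number of such $n$ is
\[
  \ll \Big( \frac{TQ}{Uq} + 1 \Big) \frac qQ \le \frac TU + M^{1-\epsilon} \ll \frac TU.
\]
Each of them is at most $K^3$, and so has $O(\log K) = O(Y)$ prime factors. We use this with $(m,T,Q) = (r,2R,Q_0)$ and with $(m,T,Q) = (rp,4RP,Q_1)$. It follows that the number of $(r,p)$ for which $(k,k')$ or $(k_1,k_1')$ is not balanced is
\begin{equation}\label{eq3.4}
  \ll RPY^2/U = RPY^{-3}.
\end{equation}

Let $\mathcal R$ be the set of primes $r$ for which $(k,k')$ is balanced. Distinct $r, \tilde r \in \mathcal R$ have distinct Farey pairs. Indeed, $(k,k')$ determines $l$ modulo $k$ by \eqref{eq2.3}, so equality of the pairs would give
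\[
  \|(r - \tilde r)\alpha\| \le \frac 1{kk'} \le \frac{U^2}{K^2} < \frac 1{2q}.
\]
This contradicts \eqref{eq2.1}, because $|r - \tilde r| < R \le q/2$. As the entries of a Farey pair are positive and coprime, the determinant $k\tilde k' - k'\tilde k$ of the two pairs is nonzero. It is at most $K^4$ in absolute value, and therefore has $O(Y)$ prime factors.

For a primitive pair $\sigma$ modulo $W^2$, let $\mathcal R_\sigma$ be the set of $r \in \mathcal R$ with $(k,k') \equiv \sigma \pmod{W^2}$. For a line $\xi$ through the origin of $\mathbb F_p^2$, let $\nu_\sigma(p,\xi)$ be the number of $r \in \mathcal R_\sigma$ for which $(k,k')$ spans $\xi$ modulo $p$. Two Farey pairs span the same line exactly when $p$ divides their determinant. Hence,
\begin{equation}\label{eq3.5}
  \sum_p \sum_\xi \nu_\sigma(p,\xi)^2 \ll P|\mathcal R_\sigma| + Y|\mathcal R_\sigma|^2.
\end{equation}

Next, we compare the two Farey pairs attached to $(r,p)$, assuming that both are balanced. Define a matrix $\gamma$ by
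\begin{equation}\label{eq3.6}
  \begin{pmatrix} k & k' \\ l & l' \end{pmatrix} \gamma = \begin{pmatrix} pk_1 & pk_1' \\ l_1 & l_1' \end{pmatrix}.
\end{equation}
By \eqref{eq2.3}, $\gamma$ has integer entries and determinant $p$. Subtracting $r\alpha$ times the first row from the second on both sides and solving for $\gamma$, we get
\[
  \gamma = \begin{pmatrix} l' - k'r\alpha & -k' \\ kr\alpha - l & k \end{pmatrix}
  \begin{pmatrix} pk_1 & pk_1' \\ l_1 - k_1rp\alpha & l_1' - k_1'rp\alpha \end{pmatrix}.
\]
Thus, by \eqref{eq2.3} again, the entries of $\gamma$ are bounded in absolute value by
\[
  \frac U{Q_0} \cdot 2PQ_1 + Q_0 \cdot \frac U{Q_1} = 3UP^{1/2}.
\]
The first row of \eqref{eq3.6} reads $(k,k')\gamma = p(k_1,k_1')$. This has two consequences. First, $\gamma$ has rank one modulo $p$, since its determinant is $p$, and so $(k,k')$ spans its left kernel modulo $p$. Second, $p \nmid W$, so if $r \in \mathcal R_\sigma$ and $(k_1,k_1')$ is bad, then $\sigma\gamma$ is bad.

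Let $\Gamma_\sigma$ be the set of all integer $2 \times 2$ matrices $\gamma$, of any determinant, whose entries are at most $3UP^{1/2}$ in absolute value and for which $\sigma\gamma$ is a bad pair. Since $\sigma$ is primitive, $\gamma \mapsto \sigma\gamma$ is a surjective additive homomorphism from the matrices modulo $W^2$ to the pairs modulo $W^2$. Therefore $\Gamma_\sigma$ lies in at most $\rho W^8$ residue classes modulo $W^2$. As $W^2 \le P^{1/2}$, we deduce that
\begin{equation}\label{eq3.7}
  |\Gamma_\sigma| \ll \rho W^8 \big( UP^{1/2}W^{-2} \big)^4 = \rho U^4P^2.
\end{equation}
Let $\Omega_\sigma$ be the set of $(p,\xi)$ such that $\xi$ is the left kernel modulo $p$ of a matrix in $\Gamma_\sigma$ of determinant $p$. Then $|\Omega_\sigma| \le |\Gamma_\sigma|$. By the preceding paragraph, the number of $(r,p)$ for which both Farey pairs are balanced and $(k_1,k_1')$ is bad is at most
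\begin{align}\label{eq3.8}
  \sum_\sigma \sum_{(p,\xi) \in \Omega_\sigma} \nu_\sigma(p,\xi)
  &\ll \rho^{1/2}U^2P \sum_\sigma \big( P^{1/2}|\mathcal R_\sigma|^{1/2} + Y^{1/2}|\mathcal R_\sigma| \big) \\
  &\ll \rho^{1/2}U^2P \big( P^{1/2}W^2R^{1/2} + Y^{1/2}R \big) \ll RPY^{-19}. \notag
\end{align}
The first line follows from Cauchy's inequality, \eqref{eq3.5} and \eqref{eq3.7}. In the second we used that there are at most $W^4$ classes $\sigma$, together with \eqref{eq3.2} and \eqref{eq3.3}.

The bounds \eqref{eq3.4} and \eqref{eq3.8} are $o(RP(\log M)^{-2})$. We may therefore fix $r$ and $p$ for which $(k_1,k_1')$ is balanced and good. Goodness provides a point in each of the three disjoint sets $\mathcal B_i$. The primes $r$ and $p$ exceed $D$, so by \eqref{eq3.1} each of them divides $k_1u + k_1'u'$ for at most one of these points. Hence there are a point $(u,u') \in \mathcal B_1 \cup \mathcal B_2 \cup \mathcal B_3$ and a $d \in \mathcal D$ such that the integer $n = k_1u + k_1'u'$ satisfies
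\[
  \gcd(n,d^2) = d, \qquad \gcd(n,rp) = 1.
\]
We choose
\[
  q_1 = rpd, \qquad q_2 = n/d, \qquad b = l_1u + l_1'u'.
\]
Then $q_1$ and $q_2$ are coprime integers. Since $ZQ_1 < n \le 6ZQ_1$ and $ZQ_1 = KD/8$, we have
\[
  M/8 < q_1 \le M, \qquad K/16 < q_2 \le K.
\]
Finally, \eqref{eq2.3} and the balance of $(k_1,k_1')$ yield
\[
  |q_1q_2\alpha - b| \le u|k_1rp\alpha - l_1| + u'|k_1'rp\alpha - l_1'| \le \frac{6ZU}{Q_1} = \frac{48U}{KH} = \frac{48}{KY^2}.
\]
Dividing by $q_1q_2$, we find that $|\alpha - b/(q_1q_2)| \ll (MK^2Y^2)^{-1}$. As $Y$ is large, this proves Theorem \ref{th2}, subject to Lemma \ref{l1}.

\section{Estimation of $\rho$}
\label{s4}

We first construct $W$ and $\mathcal D$, by the greedy method familiar from the Gilbert--Varshamov bound. Put $z = t(\log t)^2$. For large $t$, the interval $(z,2z]$ contains at least $6000t$ primes. Let $W$ be the product of $6000t$ of them, so that $W \le (2z)^{6000t} \le t^{7000t}$.

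Choose a maximal family of $20t$-element sets of prime factors of $W$ in which any two members share fewer than $t$ primes. By maximality, every $20t$-element set shares at least $t$ primes with some member. The size of the family is therefore at least
\[
  \binom{6000t}{20t} \binom{20t}t^{-1} \binom{5999t}{19t}^{-1}
  = \binom{6000t}t \binom{20t}t^{-2} \ge \frac{6000^t}{(20e)^{2t}} \ge 2^t.
\]
The product of the primes in any member lies in $(z^{20t}, 2^{20t}z^{20t}]$. Hence, for some $D \ge z^{20t}$, the set $\mathcal D$ of those products that lie in $(D,2D]$ satisfies
\begin{equation}\label{eq4.1}
  |\mathcal D| \ge \frac{2^t}{20t}, \qquad \gcd(d,\tilde d) \le (2z)^t \le D^{1/19} \quad (d, \tilde d \in \mathcal D, \ d \ne \tilde d).
\end{equation}
Clearly $t^{20t} \le D \le W$. Since $H \le 2^t$, we also have $Z \ge D^{1/3}$.

Now choose $(s,s')$ uniformly at random from the primitive pairs modulo $W^2$. Its reductions modulo $\varpi^2$, for the primes $\varpi \mid W$, are independent. Fix a pair $(u,u')$ that is primitive modulo $\varpi^2$. After an invertible linear change of variables, we may take $su + s'u'$ as the first coordinate of our random pair. Of the $\varpi^4 - \varpi^2$ primitive pairs modulo $\varpi^2$, exactly $(\varpi - 1)(\varpi^2 - \varpi)$ have first coordinate divisible by $\varpi$ but not by $\varpi^2$. Thus, if $g \mid W$ and $(u,u')$ is primitive modulo $g^2$, the condition
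\begin{equation}\label{eq4.2}
  \gcd(su + s'u', g^2) = g
\end{equation}
holds with probability
\[
  \lambda(g) = \prod_{\varpi \mid g} \frac{\varpi - 1}{\varpi(\varpi + 1)}.
\]
By symmetry, for each fixed primitive $(s,s')$ it holds for a proportion $\lambda(g)$ of the primitive pairs $(u,u')$ modulo $g^2$.

Let $\mathcal B$ be one of the sets $\mathcal B_i$. By M\"obius inversion, the number of points of $\mathcal B$ in a given primitive class modulo $h$ is
\[
  \sum_{\substack{f \le 2Z\\ \gcd(f,h) = 1}} \mu(f) \Big( \frac Z{fh} + O(1) \Big)^2
  = \frac{Z^2}{h^2} \sum_{\substack{f \le 2Z\\ \gcd(f,h) = 1}} \frac{\mu(f)}{f^2} + O(Z\log Z).
\]
The case $h = 1$ gives $|\mathcal B| \gg Z^2$. In general, the main term is the same for all classes. So if $J \le h^2$ is the number of primitive classes, each of them contains $|\mathcal B|/J + O(Z\log Z)$ points of $\mathcal B$. We take $h = g^2$, where $g \mid W$ and $g \le D^{1/19}$. For every primitive $(s,s')$, the number of points of $\mathcal B$ that satisfy \eqref{eq4.2} is then
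\begin{equation}\label{eq4.3}
  \lambda(g)\big( |\mathcal B| + O(g^4Z\log Z) \big) = \lambda(g)|\mathcal B| \big( 1 + O(D^{-1/10}) \big),
\end{equation}
because $Z \ge D^{1/3}$ and $1/3 - 4/19 > 1/10$.

For $d \in \mathcal D$, let $I_d$ be the number of points $(u,u') \in \mathcal B$ with $\gcd(su + s'u', d^2) = d$, and put $I = \sum_{d \in \mathcal D} I_d$. By \eqref{eq3.1}, $I_d$ is $0$ or $1$. Its expectation is
\begin{equation}\label{eq4.4}
  \mathbb E I_d = \lambda(d)|\mathcal B| \ge \Big( 1 - \frac 2z \Big)^{20t} \frac{|\mathcal B|}d \gg \frac{Z^2}D = \frac 1H.
\end{equation}
Let $d$ and $\tilde d$ be distinct elements of $\mathcal D$, put $g = \gcd(d,\tilde d)$, and condition on the residue of $(s,s')$ modulo $g^2$. The numbers $g$, $d/g$ and $\tilde d/g$ are pairwise coprime, so $I_d$ and $I_{\tilde d}$ become independent. The conditional expectation of $I_d$ is $\lambda(d/g)$ times the number of points of $\mathcal B$ that satisfy \eqref{eq4.2}. By \eqref{eq4.1} and \eqref{eq4.3}, this equals $(1 + O(D^{-1/10}))\mathbb E I_d$, uniformly in the residue on which we conditioned. The same applies to $\tilde d$, whence
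\[
  \mathbb E(I_dI_{\tilde d}) = \big( 1 + O(D^{-1/10}) \big) \, \mathbb E I_d \, \mathbb E I_{\tilde d}.
\]
Since $I_d^2 = I_d$, the variance of $I$ is at most $\mathbb E I + O(D^{-1/10}(\mathbb E I)^2)$. Chebyshev's inequality, \eqref{eq4.1} and \eqref{eq4.4} now give
\[
  \mathbb P(I = 0) \ll \frac 1{\mathbb E I} + D^{-1/10} \ll \frac H{|\mathcal D|} + t^{-2t} \ll Ht2^{-t}.
\]
A primitive pair is bad only if $I = 0$ for one of the three choices of $\mathcal B$. Therefore $\rho \ll Ht2^{-t}$. This establishes Lemma \ref{l1}, and with it Theorem \ref{th2}.

\end{document}
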